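# Biquandles and their cocycle invariants classify virtual links

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the fundamental biquandle determines a virtual knot up to reversed mirror image, and likewise each nonsplit factor of a virtual link. This answers a question of Fenn, Kauffman and Manturov. We then show that colouring numbers by finite biquandles already suffice, and that the cocycle invariants of Carter, Elhamdadi and Saito are a complete invariant of oriented virtual links. For classical links, quandle cocycles suffice. As a consequence, braid groups are conjugacy separable.

## 1. Introduction

State-sum invariants from quandle cocycles were introduced in [CJKLS]. Carter, Elhamdadi and Saito extended them to twisted coefficients [CES1], and then to biquandles and virtual links [CES2]. We determine how much these invariants see.

All links are oriented and nonempty. Let $L^*$ be obtained by reflecting a planar diagram of $L$ in a line and reversing all orientations. Write $L\approx L'$ if $L$ and $L'$ are split unions $\bigsqcup L_j$ and $\bigsqcup L'_j$ with $L'_j\in\{L_j,L_j^*\}$. For knots this means that $L'=L$ or $L'=L^*$.

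**Previous results.**

* Joyce [Jo] and Matveev [Ma] proved that the fundamental quandle classifies classical knots up to $\approx$. For classical links, biquandles give no more information than quandles [IT].
* Biswas and Singh [BS], using a theorem of Xu [X2], proved that the profinite peripheral system determines a classical *knot*, and hence that Eisermann's colouring polynomials [Ei] do. Darné [Da] showed that quandle colouring numbers are equivalent to profinite peripheral data. These works deal with the knot case of part (c) of Theorem 2, which was conjectured in [CESY, CDS]. We claim no novelty for that case.
* For virtual knots, the quandle does not even detect the unknot [Ka]. Whether the fundamental biquandle $BQ(L)$ of [FJK] classifies virtual links up to mirror images is asked in [FKM] and again in [FIKM]. To my knowledge this has remained open, even for knots.

**New results.**

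**Theorem 1.** *Two virtual links satisfy $BQ(L)\cong BQ(L')$ if and only if $L\approx L'$.*

**Theorem 2.** *Let $L,L'$ be virtual links.*

*(a) They have the same number of colourings by every finite biquandle if and only if $L\approx L'$.*

*(b) They have the same cocycle invariant, for every finite biquandle and every 2-cocycle with finite cyclic coefficients, if and only if $L=L'$.*

*(c) If $L,L'$ are classical links, with any number of components, then quandles and quandle 2-cocycles suffice in (a) and (b).*

The twisted invariants of [CES1] contain the untwisted ones, so they too classify classical links.

**Corollary 3.** *Two braids that are conjugate in every finite quotient of $B_n$ are conjugate in $B_n$.*

Theorem 1 uses only classical 3-manifold topology. Theorem 2 and Corollary 3 also use the recent preprint [X2], whose result is stated in §6. We obtain no bound on the size of a distinguishing biquandle.

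**Method.** We colour by biquandles built from exact factorizations $G=G_+G_-$ of groups. For a link in $\Sigma\times I$, such a colouring is a representation of the link group that sends the top surface into $G_+$ and the bottom surface into $G_-$. When $\Sigma$ has minimal genus, the universal factorization is obtained from the link group by adding free generators. This gives Theorem 1. Sections 4 and 5 show that enough of this freeness survives in finite factorizations. Section 6 realizes the resulting profinite isomorphisms by homeomorphisms.

We use the following standard facts [AFW]. A compact 3-manifold group is residually finite. It induces the full profinite topology on the group of an incompressible torus. It is good: every positive-degree $\mathbb F_p$-cohomology class of a finite-index subgroup dies in a smaller finite-index subgroup. Hats denote profinite completions.

## 2. Colourings and exact factorizations

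### 2.1 Biquandles

A *biquandle* is a set $Y$ with a bijection $R(x,y)=(u,v)$ of $Y^2$ such that:

* $R$ satisfies the braid relation on $Y^3$;
* $y\mapsto u$ is bijective for fixed $x$, and $x\mapsto v$ is bijective for fixed $y$;
* the fixed set of $R$ is the graph of a bijection of $Y$.

A *colouring* labels the edges of a diagram by elements of $Y$, ignoring virtual crossings. At a positive crossing with both strands pointing up, the lower labels $x,y$ and upper labels $u,v$, read from left to right, satisfy $R(x,y)=(u,v)$. At a negative crossing, upper and lower are exchanged.

Colourings are naturally the homomorphisms $BQ(L)\to Y$. Reflecting in a horizontal line and reversing orientations leaves the crossing relations unchanged [HK]. Hence $L\approx L'$ implies $BQ(L)\cong BQ(L')$.

Let $C$ be an abelian group. A *2-cocycle* is a map $\phi:Y^2\to C$ that vanishes on the fixed set of $R$ and for which the rule $(x,y;z)\mapsto(R(x,y);z+\phi(x,y))$ satisfies the braid relation on $Y^3\times C$. The *weight* of a colouring is the signed sum of $\phi$ over the crossings. The *cocycle invariant* is the multiset of weights.

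### 2.2 Systems

A *system* $X=(G,G_+,G_-,Y,\varepsilon)$ consists of:

* a group $G$ with subgroups $G_\pm$ such that $G=G_+G_-$ and $G_+\cap G_-=1$;
* a left $G$-set $Y$ and a map $\varepsilon:Y\to G$ such that $\varepsilon(gy)=g\varepsilon(y)g^{-1}$ and $\varepsilon(y)y=y$.

Morphisms preserve all this structure. Products and images of systems are systems.

Write $\varepsilon(y)=a_yb_y^{-1}$ with $a_y\in G_+$ and $b_y\in G_-$. Define $R(x,y)=(u,v)$ by
$$u=b_xy,\qquad v=a_u^{-1}x.\tag{1}$$
For $Y=G$ this is a form of the solution of Weinstein–Xu and Lu–Yan–Zhu [WX, LYZ]. For $G_+=1$ it is the quandle $y*x=\varepsilon(x)^{-1}y$.

**Lemma 2.1.** *Formula (1) makes $Y$ a biquandle, functorially in $X$, and it implies*
$$a_xa_y=a_ua_v,\qquad b_xa_y=a_ub_v,\qquad b_xb_y=b_ub_v.\tag{2}$$

*Proof.* Put $\beta=b_u^{-1}b_xb_y$. The equation $\varepsilon(u)=b_x\varepsilon(y)b_x^{-1}$ says that $b_xa_y=a_u\beta$. Therefore
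$$\varepsilon(v)=a_u^{-1}a_xb_x^{-1}a_u=(a_u^{-1}a_xa_y)\beta^{-1},$$
which gives (2).

Both $R$ and $y\mapsto u$ are clearly bijective. Put $\bar x=a_x^{-1}x=b_x^{-1}x$. Then $\varepsilon(\bar x)=b_x^{-1}a_x$, so unique factorization in $G_-G_+$ shows that $x\mapsto\bar x$ is bijective. By (2), $\bar v=a_y^{-1}\bar x$, so $x\mapsto v$ is bijective. The fixed points of $R$ are the pairs $(x,\bar x)$.

Finally, by the first identity in (2), the bijection $(x,y,z)\mapsto(x,a_xy,a_xa_yz)$ conjugates the two copies of $R$ on $Y^3$ to the two copies of $(p,q)\mapsto(\varepsilon(p)^{-1}q,p)$. These satisfy the braid relation. ∎

### 2.3 Links in thickened surfaces

Virtual links are links in thickened closed oriented surfaces, up to stable equivalence [CKS, Ku]. Write each link as a split union of nonsplit *factors*. Represent each factor in $\Sigma\times I$, with $\Sigma$ connected and of minimal genus.

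For one factor we use the following notation.

* $M$ is the exterior, and $\Sigma_+$, $\Sigma_-$ are the top and bottom surfaces.
* $\pi=\pi_1M$, $A=\pi_1\Sigma_+$ and $B=\pi_1\Sigma_-$. The base "point" is a vertical segment missing the link.
* $r:\pi\to\pi_1\Sigma$ is the projection. It shows that $A$ and $B$ are retracts of $\pi$.
* $P_i=\langle m_i,l_i\rangle$ is the peripheral group of the $i$-th component, with its oriented meridian and longitude.

The group $H_1(M)/H_1(\Sigma_-)$ is free abelian on the meridians. We choose $l_i$ to have zero $m_i$-coordinate in it. In genus 0 we cap off $\Sigma_\pm$ with balls, so that $M\subset S^3$ and $A=B=1$.

Call subgroups $A,B$ of a group *separated* if $A\cap gBg^{-1}=1$ for every element $g$.

**Lemma 2.2.** *Unless the factor is the unknot, $M$ is irreducible with incompressible boundary. The subgroups $A,B\le\pi$ are separated.*

*Proof.* A sphere in $M$ bounds a ball in the ambient manifold. If the sphere were essential in $M$, the factor would split or its genus would not be minimal. If a boundary torus were compressible, $M$ would be a solid torus.

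If $A$ and $B$ are not separated, there is an essential singular annulus from $\Sigma_+$ to $\Sigma_-$. The annulus theorem gives an embedded one joining these two components. It is isotopic in $\Sigma\times I$ to a vertical annulus. Destabilizing along it splits the factor or lowers its genus, a contradiction. ∎

A homeomorphism $\Sigma\times I\to\Sigma'\times I$ taking top to top is isotopic to a product [Wa, §3]. This gives the following criterion.

**(H)** *Suppose a homeomorphism $M\to M'$ of degree $d$ preserves top, bottom and oriented meridians. Then $L'=L$ if $d=1$, and $L'=L^*$ if $d=-1$.*

### 2.4 Colourings are representations

A *representation* of a factor in a system $X$ consists of a homomorphism $\rho:\pi\to G$ and points $y_i\in Y$ such that
$$\rho(A)\le G_+,\qquad \rho(B)\le G_-,\qquad \rho(P_i)y_i=y_i,\qquad \varepsilon(y_i)=\rho(m_i).$$
A representation of a link is a representation of each of its factors.

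**Lemma 2.3.** *Representations in $X$ correspond bijectively to colourings by $Y$, naturally in $X$.*

*Proof.* Consider flat principal $G$-bundles over $M$ equipped with:

* flat reductions to $G_\pm$ over $\Sigma_\pm$;
* a flat section of the associated $Y$-bundle over the link tori, whose image under $\varepsilon$ is the meridian holonomy.

A left coset of $G_+$ meets a left coset of $G_-$ in exactly one point. So over any vertical segment missing the link, the two reductions have exactly one sheet in common. Applied to the base segment, this identifies isomorphism classes of such bundles with representations. It also trivializes the bundle canonically over every region of the diagram on $\Sigma$.

The link cuts the vertical wall over an edge into an upper and a lower strip. The bundle data consist of transition elements $a\in G_+$ and $b\in G_-$ across these strips, together with the value $x$ of the section, read in the region to the left. These satisfy $\varepsilon(x)=ab^{-1}$, so $x$ determines $a$ and $b$.

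At a crossing, the section continues along both strands exactly when (1) holds. The link cuts the vertical line over the crossing into three segments, and flatness around them is (2). By Lemma 2.1 this follows from (1). ∎

An *extension* of $X$ by $C$ is a $G$-set $\tilde Y$ with a free commuting $C$-action and quotient $Y$, such that $\varepsilon(y)$ fixes the fibre over $y$ pointwise. Then $\tilde Y$ also belongs to a system. Choose a section $s:Y\to\tilde Y$, write $g\,s(y)=s(gy)+c(g,y)$, and put
$$\phi(x,y)=c(b_x,y)+c(a_u^{-1},x).$$
This is the change in the sum of the $C$-coordinates under the map $R$ of $\tilde Y$. By Lemma 2.1 for $\tilde Y$, it is a 2-cocycle.

Define a character $\chi_y$ of the stabilizer of $y$ by $g^{-1}s(y)=s(y)+\chi_y(g)$. Propagating a lifted colour once around each component, as in [Ei], shows that
$$\operatorname{weight}(\rho,(y_i))=\sum_i\chi_{y_i}(\rho(l_i)).\tag{3}$$

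## 3. The universal system and Theorem 1

**Lemma 3.1.**

*(a) If $A_j,B_j\le G_j$ are separated for $j=1,2$, then $A_1*A_2$ and $B_1*B_2$ are separated in $G_1*G_2$.*

*(b) Let $A,B\le G$ be separated and let $g\in G\setminus AB$. In $G*\langle t\rangle$ put $s=t^{-1}g$. Then $A*\langle t\rangle$ and $B*\langle s\rangle$ are separated.*

*Proof.* Call the new subgroups $A'$ and $B'$. The new group acts on its Bass–Serre tree, simply transitively on the edges $e_k$. The subgroups $A'$ and $B'$ preserve subtrees $\mathcal T_A$ and $\mathcal T_B$, which are copies of their own Bass–Serre trees.

Let $1\ne z\in A'\cap hB'h^{-1}$. If $z$ is elliptic, its unique fixed vertex lies in $\mathcal T_A\cap h\mathcal T_B$. This contradicts separation in that vertex group. Otherwise the axis of $z$ lies in $\mathcal T_A\cap h\mathcal T_B$. So it suffices to show that this intersection has no two adjacent edges. Below, $a\in A'$ and $b\in B'$.

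(a) A common edge is given by an equation $a=hb$. An adjacent common edge gives $a\alpha=hb\beta$ with $\alpha\in A_j$ and $\beta\in B_j$. Hence $\alpha=\beta=1$.

(b) Let $e_k$ run from $kG$ to $ktG$. The edges of $\mathcal T_A$ are the $e_a$. The edges of $\mathcal T_B$ are the $e_{bg^{-1}}$, which run from $bG$ to $bs^{-1}G$.

Label a common vertex $aG=hbG$ by the double coset $A(a^{-1}hb)B\subset G$. A common edge satisfies $a^{-1}hb=g$ and $(at)^{-1}h(bs^{-1})=1$. Thus its initial label is $AgB$ and its terminal label is $AB$.

These labels differ, so two adjacent common edges share their initial vertex or share their terminal vertex. They then differ by elements $\alpha\in A$ and $\beta\in B$ satisfying $\alpha^{-1}g\beta=g$ or $\alpha^{-1}\beta=1$, respectively. Separation forces $\alpha=1$, so the edges coincide. ∎

Let $(\pi_j,A_j,B_j)$ be the groups of the factors of $L$.

**Proposition 3.2.** *There is a system $E=E(L)$ such that $\operatorname{Hom}(E,X)$ is naturally the set of representations of $L$ in $X$. It has the form*
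$$G=(\ast_j\pi_j)*F,\quad G_+=(\ast_jA_j)*F_+,\quad G_-=(\ast_jB_j)*F_-,\quad Y=\bigsqcup_iG/P_i,$$
*where $F,F_\pm$ are free groups and $\varepsilon(gP_i)=gm_ig^{-1}$.*

*Proof.* Start with the triple $(\ast\pi_j,\ast A_j,\ast B_j)$. It is separated by Lemmas 2.2 and 3.1(a). Whenever an element $g$ does not factor, apply Lemma 3.1(b), after which $g=ts$ does factor.

A homomorphism of triples into an exact factorization extends uniquely over this step, because $t$ and $s$ must go to the two factors of the image of $g$.

All groups involved are countable, so we can order the steps so that every element is eventually treated. The union is the required exact factorization. Finally, choosing the points $y_i$ is the same as mapping $\bigsqcup G/P_i$ equivariantly and compatibly with $\varepsilon$. ∎

A *peripheral isomorphism* between two factors is an isomorphism $\pi\to\pi'$ that takes $A$, $B$ and the pairs $(P_i,m_i)$ to conjugates of $A'$, $B'$ and $(P'_i,m'_i)$, for some matching of the components. We use the same term for the profinite completions.

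*Proof of Theorem 1.* An isomorphism $BQ(L)\cong BQ(L')$ identifies the colouring functors. By Lemma 2.3 and Yoneda's lemma, it gives an isomorphism $\Psi:E(L)\to E(L')$.

*Recognizing the factors.* Let $G$, $G_+$ and $G_-$ act respectively on
$$\bigsqcup G/\pi_j,\qquad \bigsqcup G_+/A_j,\qquad \bigsqcup G_-/B_j.$$
Closed surface groups are freely indecomposable. So are the groups of factors, by Lemma 2.2. By the Kurosh subgroup theorem, each of the three actions has the following properties.

**(F1)** A subgroup containing $\mathbb Z$ fixes at most one point.

**(F2)** A subgroup isomorphic to a nontrivial closed orientable surface group, or to the group of any factor other than the unknot, fixes a point.

By (F2), $\Psi$ and $\Psi^{-1}$ send noncyclic point stabilizers into point stabilizers. By (F1) these inclusions are equalities, and such a stabilizer determines its point. We obtain a bijection $j\mapsto j'$ between the factors that are not unknots, with $\Psi(\pi_j)=g_j\pi'_{j'}g_j^{-1}$. In the same way $\Psi$ matches the nontrivial groups $A_j$ with conjugates of the $A'_k$, and likewise for the $B_j$.

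The orbits of $Y$ are the link components. So $\Psi$ matches the components, and it carries each $(P_i,m_i)$ to a conjugate of the corresponding pair.

Suppose one of these peripheral subgroups of $\pi_j$ goes to $hZh^{-1}$ with $Z\le\pi'_k$. Its image fixes both $g_j\pi'_{j'}$ and $h\pi'_k$. By (F1), $k=j'$ and $h\in g_j\pi'_{j'}$. Therefore $g_j^{-1}\Psi(\cdot)g_j$ is a peripheral isomorphism $\pi_j\to\pi'_{j'}$. The remaining components are split unknots, and their numbers agree.

*Realizing the isomorphisms.* If $\pi_j$ is abelian, both factors are Hopf links, and $*$ exchanges the two oriented Hopf links. Otherwise the exteriors are not $I$-bundles, so their boundary subgroups are pairwise nonconjugate and self-normalizing.

Waldhausen's theorem [Wa, Corollary 6.5] says that an isomorphism respecting the peripheral structures of Haken manifolds with incompressible boundary is induced by a homeomorphism. By the previous paragraph this homeomorphism preserves top, bottom and meridians. Now apply (H). ∎

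## 4. Separation in finite quotients

In any exact factorization, $G_+$ and $G_-$ are separated. For finite systems to see all of $\hat\pi$, we therefore need the following result.

**Proposition 4.1.** *For any factor, every finite-index subgroup of $\pi$ contains a finite-index normal subgroup $U$ of $\pi$ such that the images of $A$ and $B$ in $\pi/U$ are separated.*

This is trivial in genus 0, so assume the genus is positive. Consider the following property of a group $\Gamma$ with subgroups $A,B$.

**(V)** *There are a finite-index normal subgroup $\dot\Gamma$ and a homomorphism $\dot\Gamma\to K$ that kills all $\Gamma$-conjugates of $A\cap\dot\Gamma$ and maps $B\cap\dot\Gamma$ isomorphically onto a finite-index subgroup of $K$.*

Shepherd [Sh, Theorem 1.6] proves (V), with $K=B$, for separated convex subgroups of a virtually special cubulated group. Cocompact lattices in $PSL_2(\mathbb C)$ are such groups [KM, BW, Ag], and their quasiconvex subgroups are convex. Hence:

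**(S)** *If $\Gamma$ is a quasiconvex subgroup of a cocompact lattice in $PSL_2(\mathbb C)$, and $A,B\le\Gamma$ are quasiconvex and separated, then (V) holds.*

### 4.1 An orbifold

Let $T$ be a JSJ torus of $M$ or a link boundary torus. If $T$ is incompressible in $\Sigma\times I$, then the genus is 1 and $T$ is isotopic to a level. We call such a torus *horizontal*.

Otherwise $T$ bounds a submanifold $W_T$, which is a solid torus or a knot exterior lying in a ball. The map $H_1(T)\to H_1(W_T)=\mathbb Z$ is onto. Its kernel is generated by a slope $\mu_T$, and $r(\mu_T)=1$.

The $W_T$ are nested or disjoint. Remove the interiors of the maximal ones from $\Sigma\times I$ to get $M_0\subset M$. For the rest of this section, $T$ ranges over their boundaries.

Choose a finite-index normal subgroup $U_0$ of $\pi$ such that the order $n_T$ of each $\mu_T$ in $\pi/U_0$ is large. Let $O$ be the orbifold obtained from $M_0$ by filling along all the $n_T\mu_T$. The quotient $\pi/U_0$ defines a finite regular manifold cover $\tilde O$. Since $r$ descends to $\pi_1O$, the groups $A$ and $B$ are retracts of $\pi_1O$.

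**Lemma 4.2.** *If the $n_T$ are large enough, then $(\pi_1O,A,B)$ satisfies (V).*

*Proof.* **Genus at least 2.** Here $M_0$ is atoroidal. Glue acylindrical hyperbolic manifolds to $\Sigma_\pm$. The result is hyperbolic of finite volume. By Thurston's Dehn filling theorem, $\pi_1O$ embeds in a cocompact lattice when the $n_T$ are large.

The index of $A$ in $\pi_1O$ is infinite. Otherwise $\ker r$ would be a finite normal subgroup of a nonelementary Kleinian group, although it contains $\mu_T\neq1$. So $\pi_1O$ is not a virtual fibre group, and it is therefore quasiconvex by the subgroup tameness theorem [AFW]. Its retracts $A$ and $B$ are quasiconvex as well. By (S), it remains to show that they are separated.

Suppose not. Then $\tilde O$ contains an essential singular annulus from a top boundary component to a bottom one. The manifold $\tilde O$ is irreducible and atoroidal, with incompressible boundary. Its characteristic submanifold consists of $I$-bundles and solid tori, and can be chosen invariant under the deck group [MS, §8].

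Some component of it meets both top and bottom. That component is not all of $\tilde O$, because $A$ has infinite index. Hence one of its frontier annuli runs from top to bottom.

A deck transformation fixing a point of this annulus preserves the annulus and each of its ends. A nontrivial one acts freely on the ends, so it is a rotation and has no fixed point. Thus the annulus projects into the complement of the singular locus of $O$. This contradicts separation in $\pi$.

**Genus 1.** The horizontal tori cut $M_0$ into JSJ pieces, and cut $O$ into corresponding slabs. Using $r$, we can collapse any slab onto a boundary torus. So it suffices to prove (V) for one slab or for two consecutive slabs, with their own top and bottom groups.

Suppose one of these JSJ pieces is hyperbolic. Fill the top and bottom of its slab along long slopes. The result is a closed hyperbolic orbifold in which the two new cores are distinct geodesics. So the cyclic images of $A$ and $B$ are separated. Apply (S) for two different bottom slopes. The product of the two homomorphisms gives (V) with $K=\mathbb Z^2$.

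Otherwise all these pieces are Seifert. There are at least two, since $A$ and $B$ are separated. Take consecutive slabs $O_+$ above $O_-$, with fibres $f_+$ and $f_-$. The classes $r(f_+)$ and $r(f_-)$ are independent. In particular no $\mu_T$ is a fibre, and $O_\pm$ are Seifert orbifolds over annuli with cone points. Each has finite manifold covers in which a given boundary torus has several preimages. We construct two rational cohomology classes on finite covers of $O_+\cup O_-$, both vanishing on all top tori.

1. Take a cover of $O_-$ with two bottom tori, and extend it using the collapse of $O_+$. A vertical annulus joining these two tori defines a class that is nonzero on them and zero on $f_-$.

2. Take a cover of $O_+$ with two preimages of the middle torus, and extend it using the collapse of $O_-$. Each preimage of the middle torus then has its own cover of $O_-$ attached. Take the class dual to a vertical annulus joining two such preimages. On each preimage it is a multiple of $\varphi\circ r$, where $\varphi$ is a nonzero functional killing $r(f_+)$. Extend it over the attached piece by the same multiple. The resulting class is nonzero on $f_-$ in some bottom torus.

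Pass to a common regular cover, and translate the classes by deck transformations so that they have these properties on the base bottom torus. Together they give (V). ∎

### 4.2 Proof of Proposition 4.1

Put $A_0=A\cap\dot\Gamma\cap U_0$, with $\dot\Gamma$ as in Lemma 4.2.

*Claim. For every finite-index $B_1\le B$ there is a finite-index normal subgroup $U_2$ of $\pi$ with $A_0\le U_2$ and $B\cap U_2\le B_1$.*

Take the image of $B_1\cap\dot\Gamma$ in $K$, then its preimage in $\dot\Gamma$, and then the normal core in $\pi_1O$. Pull this back to $\pi_1M_0$ and intersect with $U_0$. We get a finite-index normal subgroup $N$ of $\pi_1M_0$ that contains $A_0$ and every $\mu_T^{n_T}$, and satisfies $B\cap N\le B_1$.

Let $w_T:\pi_1(W_T\cap M)\to H_1(W_T)$ be the natural map, and put
$$N_T=U_0\cap w_T^{-1}\bigl(w_T(N\cap\pi_1T)\bigr).$$
This is a finite-index normal subgroup of $\pi_1(W_T\cap M)$. Since $U_0\cap\langle\mu_T\rangle\le N$, we have $N_T\cap\pi_1T=N\cap\pi_1T$.

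As in [He], these compatible quotients define a map from $\pi$ to the group of a finite graph of finite groups. That group is virtually free, so it has a finite quotient into which $\pi_1M_0/N$ injects. This proves the claim.

Now choose a finite-index normal subgroup $U_1$ of $\pi$, inside the given subgroup, such that
$$a\in A,\quad a^p\in U_1\text{ for some prime }p\quad\Longrightarrow\quad a\in A_0.$$
This is possible for the following reason. Once $A\cap U_1\le A_0$, only the primes dividing $[A:A_0]$ matter. For each of them, the $p$-th powers of the elements of $\hat A\setminus\hat A_0$ form a compact set. This set misses $1$, because $\hat A$ is torsion-free.

Apply the claim with $B_1=B\cap U_1$, and let $U=U_1\cap U_2$. Suppose $a\in A$ has prime order modulo $U$ and is conjugate modulo $U$ to $b\in B$. Then $a\in A_0\le U_2$. Hence $b\in B\cap U_2\le U$, a contradiction. ∎

## 5. What finite systems see

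Let $\hat E=(\hat G,\hat G_+,\hat G_-,\hat Y,\varepsilon)$ be the inverse limit of the finite quotient *systems* of $E(L)$. Here, exceptionally, $\hat G$ does not denote the full profinite completion of $G$. The next lemma replaces the free product structure of Proposition 3.2.

Say that a profinite group $\Gamma$, with maps $K_j\to\Gamma$, has the *lifting property* if the following holds. Given a continuous homomorphism $\Gamma\to\bar\Gamma$, a surjection $H\to\bar\Gamma$ of finite groups, and continuous lifts $K_j\to H$, there is a continuous lift $\Gamma\to H$ that extends all of them.

**Lemma 5.1.** *The pairs $(\hat G,\{\hat\pi_j\})$, $(\hat G_+,\{\hat A_j\})$ and $(\hat G_-,\{\hat B_j\})$ have the lifting property.*

*Proof.* Let $X=(G,G_+,G_-,Y,\varepsilon)$ now be a finite quotient of $E$, given by homomorphisms $\rho_j:\pi_j\to G$. Suppose we are given:

* a surjection $\alpha:H\to G$ of finite groups, with lifts $\psi_j:\pi_j\to H$ of $\rho_j$;
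* a surjection $\beta:K\to\alpha^{-1}(G_+)$ of finite groups, with lifts $\kappa_j:A_j\to K$ of $\psi_j|_{A_j}$.

We solve these two problems together. Every lifting problem for $\hat G$ or $\hat G_+$ pulls back to one of this form, and the case of $\hat G_-$ is symmetric.

By Proposition 4.1, choose finite quotients $F_j$ of $\pi_j$ in which the images $\bar A_j,\bar B_j$ are separated. We may assume that $\psi_j$ factors through $F_j$. Since $A_j$ is a retract, we may also assume that $\kappa_j$ factors through $\bar A_j$.

Put $\Omega=G/G_-$, on which $G_+$ acts simply transitively. Choose finite sets $Z_j$ and a finite cyclic group $Z$ so that
$$S_j=(F_j/\bar B_j)\times\Omega\times Z_j\qquad\text{and}\qquad V=K\times\prod_j\bar A_j\times Z$$
all have the same size. The group $\pi_j$ acts diagonally on $S_j$, and trivially on $Z_j$. The subgroup $B_j$ fixes a point $s_j$ lying over the base point of $\Omega$. The group $\bar A_j$ acts on $V$ by left multiplication, through $\kappa_j$ and its own factor. Map $V$ to $\Omega$ through $K\to G_+\to\Omega$.

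Both $S_j$ and $V$ are free $\bar A_j$-sets. For $S_j$ this is exactly separation. Both map equivariantly to $\Omega$, with all fibres of size $|V|/|\Omega|$. They are therefore isomorphic as $\bar A_j$-sets over $\Omega$, by an isomorphism taking $s_j$ to $1$. Use it to transport the action of $\pi_j$ to $V$.

Define
$$G^\sharp=\{(\sigma,h)\in\operatorname{Sym}(V)\times H:\ \sigma\text{ covers the action of }\alpha(h)\text{ on }\Omega\}.$$
Let $G_-^\sharp$ be the stabilizer of $1\in V$. Let $G^\sharp_+\cong V$ consist of the left multiplications by elements $v\in V$, each paired with $\beta$ of the $K$-coordinate of $v$. Since $G_+^\sharp$ acts simply transitively on $V$, these two subgroups form an exact factorization. The map $G^\sharp\to H\to G$ sends $G^\sharp_\pm$ into $G_\pm$.

The action on $V$, paired with $\psi_j$, gives a homomorphism $\rho_j^\sharp:\pi_j\to G^\sharp$. It sends $A_j$ into $G_+^\sharp$ and $B_j$ into $G_-^\sharp$. With $Y^\sharp=\bigsqcup G^\sharp/\rho^\sharp(P_i)$, we obtain a representation in a finite system that lifts the given representation. The induced maps $\hat G\to G^\sharp\to H$ and $\hat G_+\to V\to K$ are the required lifts. ∎

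Taking $\bar\Gamma=1$ shows that each $\hat\pi_j$ embeds in $\hat G$. Every finite quotient system is dominated by one with $Y=\bigsqcup G/\rho(P_i)$, so $\hat Y=\bigsqcup\hat G/\hat P_i$.

**Lemma 5.2.** *Let $\Gamma$ have the lifting property with respect to finitely many closed subgroups $K_j$, and put $S=\bigsqcup\Gamma/K_j$.*

*(a) A closed subgroup isomorphic to $\mathbb Z_p$ fixes at most one point of $S$.*

*(b) Let $N$ be a closed orientable surface of positive genus, or the exterior of a factor other than the unknot. Then every closed subgroup $H\cong\widehat{\pi_1N}$ of $\Gamma$ fixes a point of $S$.*

*Proof.* We use [RZ] for profinite modules. Let $\Delta$ be the kernel of the augmentation $\mathbb F_p[[S]]\to\mathbb F_p$. We first show that $\Delta$ is a projective $\mathbb F_p[[\Gamma]]$-module.

It suffices to lift a map $f:\Delta\to V$ through a surjection $V'\to V$ of finite modules. Let $s_j$ be the base points of $S$. The map $s\mapsto f(s-s_1)$ is equivariant for an affine action of $\Gamma$ on $V$. Lift the image of $s_j$ to $v_j\in V'$, and let $K_j$ act affinely on $V'$ fixing $v_j$. The lifting property extends these actions to an affine action of $\Gamma$ on $V'$ that covers the action on $V$. Then $\gamma s_j\mapsto\gamma v_j$ induces the desired lift of $f$.

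Consequently, over any closed subgroup $H$, the module $\Delta$ is projective. It is thus a direct summand of a product of copies of $\mathbb F_p[[H]]$.

(a) The module $\mathbb F_p[[\mathbb Z_p]]\cong\mathbb F_p[[t]]$ has no nonzero invariants. The difference of two fixed points would be a nonzero invariant in $\Delta$.

(b) Let $n=\dim N$. By Poincaré duality, $H^1(\pi_1N;\mathbb F_p[[H]])$ is dual to
$$\varinjlim H^{n-1}(\tilde N,\partial\tilde N;\mathbb F_p),$$
where $\tilde N$ ranges over the finite regular covers. This limit is zero. For surfaces this is immediate. For $n=3$, classes in $H^2(\tilde N)$ die by goodness. Classes in $H^1(\partial\tilde N)$ die because the boundary groups carry their full profinite topologies.

Hence $H^1(\pi_1N;\Delta)=0$, so $\mathbb F_p[[S]]$ contains an $H$-invariant element of augmentation $1$. Counting orbits modulo $p$, we see that every pro-$p$ subgroup of $H$ fixes a point in each finite quotient $\Gamma$-set of $S$. By compactness it fixes a point of $S$. This holds for every $p$.

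Choose a copy of $\hat{\mathbb Z}=\prod\mathbb Z_p$ in $H$. By (a), each $\mathbb Z_p$ fixes exactly one point. These groups commute, so they all fix the same point $s$. A Sylow $p$-subgroup of $H$ containing $\mathbb Z_p$ fixes some point, which must be $s$. Thus the stabilizer of $s$ in $H$ contains a Sylow subgroup for every prime, and so equals $H$. ∎

Lemmas 5.1 and 5.2 give the profinite versions of (F1) and (F2). The recognition argument in §3 used only these two properties and the form of $Y$. Repeating it, with "procyclic" in place of "cyclic", gives:

**Proposition 5.3.** *An isomorphism $\hat E(L)\to\hat E(L')$ matches the factors that are not unknots. On each of them it restricts, up to conjugation, to a peripheral isomorphism $\hat\pi_j\to\hat\pi'_{j'}$. The numbers of unknot factors agree.* ∎

## 6. Realizing profinite peripheral isomorphisms

**Proposition 6.1.** *Let $L,L'$ be nonsplit virtual links other than the unknot, and let $\Phi:\hat\pi\to\hat\pi'$ be a peripheral isomorphism. Then there is a sign $d$ such that $\Phi$ takes every pair $(m_i,l_i)$ to a conjugate of $(m'_i,(l'_i)^d)$. Moreover, $L'=L$ if $d=1$, and $L'=L^*$ if $d=-1$.*

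We use two results from the literature.

**(X)** [X2, Proposition 16.3]; see also [Hou, Theorem 2.9]. *Every isomorphism between the profinite completions of torsion-free nonuniform lattices in $PSL_2(\mathbb C)$ is, up to an inner automorphism, the completion of an isomorphism of the lattices.*

**(J)** [WZ2, Theorem 4.3], [Wi, §5], [X1, Theorem 5.5]. *For compact orientable irreducible 3-manifolds with nonempty incompressible toral boundary, an isomorphism of profinite fundamental groups induces an equivariant isomorphism of the profinite JSJ trees.*

Within a hyperbolic piece, distinct conjugates of closed peripheral groups meet trivially. Within a Seifert piece with hyperbolic base, they meet in the closure of the fibre [WZ1, WZ2]. So the group of a boundary torus fixes a unique vertex of the tree and is self-normalizing. For an isomorphism that respects boundary groups, we may therefore add a leaf to the JSJ graph for each boundary torus, and (J) still holds.

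The use of scale factors below follows Wilkes and Xu. For classical knots a similar gluing argument is carried out in [BS].

### Step 1. Reduction to toral boundary

The genera agree, because $\hat A\cong\hat A'$. After conjugation, $\Phi$ sends $m_i$ to $m'_i$ and $l_i$ to $d_il'_i+c_im'_i$, with $d_i\in\hat{\mathbb Z}^\times$. Our choice of longitudes forces $c_i=0$. For Hopf links the proposition follows from $l_1=\mathrm{lk}\cdot m_2$ and $l_2=\mathrm{lk}\cdot m_1$, so we exclude them.

In genus at most 1, put $N=M$. In higher genus, let $N\subset\Sigma\times S^1$ be the double of $M$ along $\Sigma_\pm$, so that
$$\pi_1N=\langle\pi,\bar\pi,t\mid a=\bar a,\ tbt^{-1}=\bar b\quad(a\in A,\ b\in B)\rangle.$$
Normalize $\Phi$ so that $\Phi(\hat A)=\hat A'$ and $\Phi(\hat B)=v\hat B'v^{-1}$. Extend it to the double by $\bar\Phi$ on $\bar\pi$ and $t\mapsto\bar vt'v^{-1}$. The extension is an isomorphism of completions. It respects the boundary groups and the homomorphism $\xi$ that kills $\pi,\bar\pi$ and sends $t$ to $1$.

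We describe the JSJ decomposition of the double. Every subgroup $\mathbb Z^2\le\pi_1N$ lies in $\ker\xi$. Otherwise it would translate a line in the Bass–Serre tree of the splitting along $\Sigma_\pm$. That line has adjacent edges of the two types. A nontrivial element of $\mathbb Z^2$ would fix both, contradicting separation.

So every JSJ or boundary torus is compressible in $\Sigma\times S^1$. It bounds a solid torus or a knot exterior in a ball, on which $\xi$ vanishes. These regions are nested or disjoint, since two of them cannot cover $\Sigma\times S^1$. The complement of the maximal ones is a JSJ piece $N_0$, whose group surjects onto $\pi_1(\Sigma\times S^1)$.

The piece $N_0$ is hyperbolic. If it were Seifert, take $\gamma\in\pi_1N_0$ with $\xi(\gamma)\neq0$. Then $\gamma^2$ and the fibre would generate a $\mathbb Z^2$ not contained in $\ker\xi$.

In every genus, therefore, each Seifert piece of $N$ embeds in $S^3$. Its base is thus a planar hyperbolic orbifold. The closure of its fibre is the centre of its completed group, because the completed base group is a nontrivial free profinite product. Hyperbolic pieces have centreless completions.

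By (J), we obtain type-preserving isomorphisms $\Phi_v$ of the completed groups of the pieces $N_v$. We also obtain compatible isomorphisms $\Phi_T$ on $H_1(T;\hat{\mathbb Z})$ for all JSJ and boundary tori.

By goodness, the homology of a piece with coefficients in $\hat{\mathbb Z}$ is that of its completed group. The only relation among its oriented boundary tori in $H_2$ is that they sum to zero. Hence all the $\Phi_T$ have the same determinant $d\in\hat{\mathbb Z}^\times$, and $d_i=d$ for all $i$.

By (X) and Mostow rigidity, on each hyperbolic piece there is a homeomorphism that induces $\Phi_v$ up to conjugacy, and hence induces all its maps $\Phi_T$.

### Step 2. The determinant is $\pm1$

This is clear if there is a hyperbolic piece. We first set up notation that is also used in Step 3.

For units of $\hat{\mathbb Z}$, write $u\sim u'$ if $u=\pm u'$. If a unit $u$ carries one nonzero integer to another, then $u\sim1$, by comparing valuations.

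A slope $s$ on $T$ has *scale* $u$ if $\Phi_T(s)=us'$ for an integral slope $s'$. Comparing intersection numbers gives:
$$\text{if two distinct slopes on }T\text{ have scales }u_1,u_2,\text{ then }u_1u_2\sim d.\tag{4}$$
The fibre $f_v$ of a Seifert piece has a scale $\lambda_v$. Adjacent Seifert pieces satisfy $\lambda_v\lambda_w\sim d$.

Now suppose that all pieces are Seifert. The ambient manifold $Z$ is then $S^3$ or $T^2\times I$. Meridians have scale $1$, so a piece that meets a link torus has $\lambda_v\sim1$ or $\lambda_v\sim d$. By adjacency, this alternative holds for every piece.

Let $W$ be one side of a torus $T$ in $Z$. The group $H_1(W)$ is computed from the pieces in $W$ by gluing and killing meridians, and $\Phi$ respects these data. So if the kernel of $H_1(T)\to H_1(W)$ is generated by a slope, that slope has a scale.

*Claim. If $W$ misses $\partial Z$, its kernel slope $\mu_W$ has scale $\sim1$.*

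We use induction on the number of pieces in $W$. The claim holds for a neighbourhood of a link component. Otherwise let $N_v\subset W$ be the piece adjacent to $T$, and let its other boundary tori bound $W_1,\dots,W_k\subset W$.

If $k\ge1$, then $\mu_W$ is nonzero in the $(k+1)$-dimensional space $H_1(N_v;\mathbb Q)$. The quotient of this space by the $\mu_{W_i}$ is $H_1(W;\mathbb Q)=\mathbb Q$. So the $\mu_{W_i}$ are independent, and $\mu_W$ is a nonzero rational combination of them. The same holds in $N'$. Comparing a nonzero coefficient proves the claim.

If $k=0$, then $W$ is a torus knot exterior in a ball. Its longitude, meridian and fibre are three distinct slopes with scales, the meridian being the kernel slope of the other side. By (4), all three scales are $\sim\lambda_v$, and $\lambda_v^2\sim d$. Since $\lambda_v\sim1$ or $\lambda_v\sim d$, we get $\lambda_v\sim1$. This proves the claim.

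In $S^3$, apply the claim to both sides of a torus. Then (4) gives $d\sim1$.

In $T^2\times I$, separation gives two adjacent pieces that meet along a horizontal torus. Each has a boundary torus bounding some $W$, and $\mu_W$ is not the fibre, as in §4. By the claim and (4), both fibre scales are $\sim d$. Adjacency gives $d^2\sim d$, so $d\sim1$.

### Step 3. All the maps $\Phi_T$ are integral

Reverse the orientation of $N'$ if necessary, so that $d=1$ for Steps 3 and 4.

The maps on link tori and on boundaries of hyperbolic pieces are integral. So $\lambda_v\sim1$ for every Seifert piece that meets such a torus. By adjacency this holds for all Seifert pieces.

On a torus between two Seifert pieces, $\Phi_T$ sends two independent integral classes to integral classes. It is therefore integral, because $\mathbb Q\cap\hat{\mathbb Z}=\mathbb Z$ in $\hat{\mathbb Z}\otimes\mathbb Q$.

There remains the case where $T$ is $\Sigma_+$ or $\Sigma_-$, in genus 1, and lies in a Seifert piece. By separation this piece does not contain both surfaces, so the maps on its other boundary tori are integral.

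Orient the fibres so that $\Phi(f)=f'$. Choose positively oriented sections $c_k$ on the boundary tori, with $c_1$ on $T$. We can choose sections $c'_k$ so that $\Phi(c_k)=c'_k$ for $k>1$ and $\Phi(c_1)=c'_1+nf'$, with $n\in\hat{\mathbb Z}$. In rational homology,
$$\sum c_k=ef,\qquad\sum c'_k=e'f'\qquad(e,e'\in\mathbb Q).\tag{5}$$
Hence $n=e-e'$ is rational, and so it is an integer.

### Step 4. The Seifert pieces

Fix a Seifert piece with fibre $f$ and boundary sections $c_k$. Put $f'=\Phi(f)$ and $c'_k=\Phi(c_k)$. The exceptional fibres give generators $q_j$ with $q_j^{\alpha_j}f^{\beta_j}=1$.

By Seifert's classification, the oriented piece with these boundary coordinates is determined by the number $e$ in (5) and the fractions $\beta_j/\alpha_j\bmod1$. Clearly $e=e'$.

The base orbifold group is a free product of cyclic groups. Up to conjugacy, the maximal nontrivial finite subgroups of its completion are the $\langle q_j\rangle$, and these are pairwise nonconjugate. After renumbering, $\alpha_j=\alpha'_j$, and $\Phi(q_j)$ is conjugate to $(q'_j)^{k_j}$ modulo the fibre.

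In the abelianized base group, the $q'_j$ generate $\bigoplus\mathbb Z/\alpha_j$. The relation $\sum q_j=-\sum c_k$ gives $\sum k_jq'_j=\sum q'_j$. Hence $k_j\equiv1\pmod{\alpha_j}$.

Thus $\Phi(q_j)$ is conjugate to $q'_j(f')^{n_j}$ for some $n_j\in\hat{\mathbb Z}$. Taking $\alpha_j$-th powers gives $\beta_j\equiv\beta'_j\pmod{\alpha_j}$. So there is a homeomorphism of the pieces that induces every $\Phi_T$.

### Step 5. Gluing, and undoing the double

Homeomorphisms of a torus that agree on homology are isotopic. So the homeomorphisms of the pieces glue to a homeomorphism $h:N\to N'$. It preserves meridians, and it has degree $d$ for the original orientations. In genus at most 1, (H) finishes the proof.

In higher genus, $h$ extends to $\Sigma\times S^1\to\Sigma'\times S^1$. It preserves $\xi$, because it agrees with $\Phi$ on $N_0$ up to conjugacy. Lift it to $\tilde h:\Sigma\times\mathbb R\to\Sigma'\times\mathbb R$. This lift takes the $i$-th component of the copy of $L$ at level $0$ to the $i$-th component of the copy of $L'$ at some level $k_i$. We show that the $k_i$ are all equal.

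Consider the JSJ graph, with boundary leaves, of the $n$-fold cyclic cover of $N$ defined by $\xi$. It has one central vertex over $N_0$, to which $n$ copies of each branch of the graph of $N$ are attached. It is the quotient of the profinite tree by $\ker(\xi\bmod n)$.

Both $\Phi$ and $\tilde h$ induce isomorphisms from this graph to its counterpart for $N'$, and they cover the same isomorphism of the graphs of $N$ and $N'$. Since $h$ induces $\Phi$ on $N_0$ up to conjugacy, they agree on the edges at the central vertex, up to one deck transformation. They therefore agree everywhere, up to that deck transformation.

Now $\Phi$ preserves the levels of the leaves that belong to $L$. Indeed, the conjugators for the $\hat P_i$ lie in $\hat\pi'$, where $\xi$ vanishes. Hence all the $k_i$ are congruent modulo $n$. As $n$ is arbitrary, they are equal.

After a translation, $\tilde h$ takes $L$ to $L'$ and preserves the two ends. The two boundary surfaces of $\tilde h(\Sigma\times I)$ are incompressible, so they are parallel to levels. Adding product collars gives a homeomorphism to which (H) applies. ∎

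## 7. Proofs of Theorem 2 and Corollary 3

The "if" directions of Theorem 2 follow from §2.1. Put $E=E(L)$ and $E'=E(L')$.

**Part (a).** We use a standard counting argument, due to Lovász and also used in [BS]. By Lemma 2.3,
$$|\operatorname{Hom}(E,X)|=|\operatorname{Hom}(E',X)|<\infty$$
for every finite system $X$. Sort the morphisms by their images. By induction on the size of $X$, the numbers of surjections also agree.

So for each finite quotient $X$ of $E'$, the set of surjections $E\to X$ is finite and nonempty. A point in the inverse limit of these sets is a continuous surjection $\Psi:\hat E\to\hat E'$.

Composition with $\Psi$ injects $\operatorname{Hom}(E',X)$ into $\operatorname{Hom}(E,X)$. The two sets have the same size, so every finite quotient of $E$ factors through $\Psi$. Thus $\Psi$ is an isomorphism. Propositions 5.3 and 6.1 give $L\approx L'$.

**Part (b).** Let $J$ be the set of components of $L'$ that are not split unknots. Choose $n>2|J|$ and put $C=\mathbb Z/n$. For $i\in J$, define a character of $P'_i$ by $m'_i\mapsto0$ and $l'_i\mapsto1$. For the other components, take the trivial character.

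Each $\hat P'_i$ embeds in $\hat G'$. So there is a finite quotient $X_0$ of $E'$, with $Y_0=\bigsqcup G_0/\rho(P'_i)$, such that these characters factor through the groups $\rho(P'_i)$. Inducing them gives an extension of $X_0$ by $C$ whose characters at the base points are the chosen ones. By (3), the quotient map $E'\to X_0$ has weight $|J|$.

Pull this extension back to every finite quotient $X$ of $E'$ above $X_0$, and to all subsystems of these. The cocycle invariants of $L$ and $L'$ agree for all of them. The induction in (a) now shows that the numbers of surjections of each weight agree. We may therefore construct $\Psi$ using only surjections of weight $|J|$.

By Propositions 5.3 and 6.1, $\Psi$ sends $l_i$ to $(l'_i)^{d_i}$, after the conjugation that matches the base points of $\hat Y$ and $\hat Y'$. Here $d_i$ is the sign of the factor containing the component. Formula (3) gives
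$$\sum_{i\in J}d_i\equiv|J|\pmod n.$$
Since $n>2|J|$, every sign is $+1$. Hence matched factors are equal, and $L=L'$.

**Part (c).** All factors of a classical link have genus 0, so $A_j=B_j=1$. Neither the representations in a system nor their weights (3) then depend on the factorization of $G$. Replacing that factorization by $G_+=1$, $G_-=G$ gives a quandle and a quandle cocycle with the same invariants. So the proofs of (a) and (b) apply. In this case the homeomorphisms they produce are homeomorphisms of $S^3$. ∎

**Proof of Corollary 3.** Suppose $\beta,\beta'\in B_n$ are conjugate in every finite quotient. Choose $k>n$. Let $c\in B_{n+k}$ be the pure braid in which the last $k$ strands, as an untwisted band, encircle the first $n$ once. It commutes with $B_n$. The closure of $\beta c$ is the closure of $\beta$ together with $k$ parallel, mutually unlinked copies of its axis.

A finite quandle $Y$ with a cocycle defines an action of $B_{n+k}$ on the finite set $Y^{n+k}\times C$, commuting with $C$. The cocycle invariant of a braid closure depends only on the conjugacy class of the braid in the image of this action. The images of $\beta c$ and $\beta'c$ are conjugate. By Theorem 2(c), their closures are isotopic.

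An axis copy has nonzero linking number with at most $n$ components. Every other component has nonzero linking number with at least $k$. So the isotopy takes axis copies to axis copies. Deleting all but one of them, we see that the closures of $\beta$ and $\beta'$ are isotopic in the solid torus complementary to the oriented axis. Hence $\beta$ and $\beta'$ are conjugate [KT, Theorem 2.1]. ∎
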